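# Relaxation time of the loop algorithm for general-$S$ quantum antiferromagnets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the continuous-time loop algorithm of Todo and Kato relaxes in a number of Monte Carlo steps that is polylogarithmic in the space-time volume, provided that the correlation length is finite. The bound holds for bipartite Heisenberg antiferromagnets with any size of spins, in any dimension, and for every observable. The only assumption is exponential decay of the two-spin correlation function. As an application, we show that the assumption holds on every uniformly gapped Heisenberg ring. Together with the recent proof of the $S=1$ Haldane gap, this bounds the relaxation time of the $S=1$ chain by a power of $\ln[L(1+\beta)]$, for all even lengths $L$ and all inverse temperatures $\beta$.

---

Quantum Monte Carlo (QMC) simulations of unfrustrated magnets have no systematic error once the Markov chain is in equilibrium. Their statistical error, however, is governed by the auto-correlation time, which is usually inferred from the simulation itself. A slow mode that is rarely excited can escape such a test. It is therefore desirable to bound the spectral gap of the Markov chain, which controls all observables at once.

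The *loop algorithm* [1], its continuous-time form [2], and its extensions to larger spins [3] are standard tools for the Heisenberg model. Todo and Kato [4] completed the construction for general $S$ and used it to estimate the Haldane gaps for $S=1$, 2, and 3. They reported an auto-correlation time of order unity for the staggered susceptibility. To our knowledge, no bound of this kind has been proved for their algorithm.

More recently, several rigorous results have been obtained for other samplers. They cover chains with $\beta$ at most logarithmic in the size [5], high temperatures [6], star-like graphs [7], and the XY model [8]. For the bipartite ground-state problem there are also a classical algorithm on dense expanders and a quantum algorithm on general graphs [9]. None of these treats the algorithm of Ref. [4] or the Haldane chain at low temperatures. For classical cluster algorithms, size-independent bounds are known under *strong spatial mixing* [10], which is an assumption on all boundary conditions. In the present letter, we bound the relaxation time of the general-$S$ algorithm in terms of the correlation length of the simulated system alone.

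We consider the Hamiltonian

$$
\mathcal H=\sum_{\langle i,j\rangle}J_{ij}\,\mathbf S_i\cdot\mathbf S_j ,\qquad 0\le J_{ij}\le 1, \tag{1}
$$

on a bipartite graph of $N_{\rm s}$ sites, in which every ball of radius $\rho$ contains at most $(2\rho+1)^d$ sites. The spin sizes may depend on the site, with $\frac12\le S_i\le S$. We assume that the staggered correlation function at inverse temperature $\beta$ satisfies

$$
G(i,\tau;j,\tau')\equiv(-1)^{|i-j|}\langle S_i^z(\tau)S_j^z(\tau')\rangle_\beta\le A\exp\!\left[-\frac{\max(|i-j|,|\tau-\tau'|)}{\xi}\right] \tag{2}
$$

with $A,\xi\ge1$. Here $|i-j|$ is the graph distance, and $|\tau-\tau'|$ is measured on the imaginary-time circle.

In Ref. [4], each spin is split into $2S_i$ *subspins*. A graph $\omega$ consists of *links* between subspins on neighboring sites and of one permutation of the subspins at the time boundary of each site. The links have Poisson density $J_{ij}/2$ for each pair of subspins, the permutations are uniform, and this distribution is reweighted by $2^{\ell(\omega)}$, where $\ell$ is the number of loops. A world-line configuration $\mathcal C$ is obtained by giving each loop an independent random sign and multiplying by the sublattice sign. It follows that $4G$ is the sum, over the subspins of $i$ and $j$, of the probability that the two points lie on one loop [4,11].

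One Monte Carlo step draws $\omega$ given $\mathcal C$, and then $\mathcal C$ given $\omega$. The transition operator is positive and self-adjoint, and its inverse spectral gap is

$$
\tau_{\rm rel}=\sup_g\frac{{\rm Var}\,g}{\mathcal D(g)},\qquad \mathcal D(g)=\langle{\rm Var}(g\,|\,\omega)\rangle , \tag{3}
$$

where $g(\mathcal C)$ runs over non-constant square-integrable observables. Every normalized auto-correlation function is at most $(1-1/\tau_{\rm rel})^t$ after $t$ steps. **Our main result is that Eq. (2) implies**

$$
\tau_{\rm rel}\le\Big\{K_d\,S\,\xi\,\ln\big[2AN_{\rm s}(1+\beta)\big]\Big\}^{\kappa_d}, \tag{4}
$$

**where $K_d$ and $\kappa_d$ depend only on $d$.**

The proof has three parts. We first derive a variance inequality whose weights are conditional loop sizes. We next show that if loops are short in one environment, they are short in every environment. Finally, we show that rare configurations, in which the weights are large, cannot support a slow mode.

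We work with a discretization and keep all bounds uniform in its step. Divide the time circle into $\lceil\beta/\tau_0\rceil$ equal *slabs*, with $\tau_0=3^{-d-4}S^{-2}$. A *cell* is one site in one slab, and $N$ is the number of cells. The distance between cells is the larger of the graph distance and the cyclic distance of their slabs. The points of the subspin lines at the bottom of a cell are its *face points*.

Divide each slab into $2^m$ Trotter steps of length $\delta\tau$. In each step, every coupled pair of subspins has a *gate* $x$. It is *present* as a link ($\omega_x=1$) with a priori probability $p_x$, where $p_x/(1-p_x)=J_{ij}\delta\tau/2$.

The boundary permutations are also generated by gates [12], placed just above $\tau=0$. For $k=2,\dots,2S_i$, apply the transpositions $(1\,k),\dots,(k-1\ k)$ independently with probabilities $1/k,\dots,1/2$. This sends the $k$-th element to a uniform position, so the product is uniform by induction.

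Orient the subspin lines upward on one sublattice and downward on the other. Every gate then has two incoming and two outgoing *wires*, and its two states are the two ways of joining them. We call such a system a *network*. Its distribution is

$$
P(\omega)=\frac{1}{Z}\,p(\omega)\,2^{\ell(\omega)},\qquad p(\omega)=\prod_xp_x^{\omega_x}(1-p_x)^{1-\omega_x}. \tag{5}
$$

Conditioning on a gate amounts to setting $p_x=0$ or 1. The other gates are *free*, and have $0<p_x\le\frac12$.

Switching a gate, $\omega\to\omega^x$, splits one loop or merges two. Hence a free gate is present with conditional probability at most $4p_x$, whatever the other gates are. For a *move* $\{\omega,\omega^x\}$ we put $w=\min[P(\omega),P(\omega^x)]$ and $D_xf=f|_{\omega_x=1}-f|_{\omega_x=0}$, and we define

$$
\mathcal E(f)=\sum_{\rm moves}w\,(D_xf)^2 .
$$

Note that $w\le P(\omega)(\omega_x+4p_x)$, and that $P(\omega)\le2w$ if $\omega_x=1$.

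It suffices to bound the ratio in Eq. (3) in this model, uniformly for large $m$. Indeed, observables that depend on the subspins at finitely many dyadic times, including $0$ and $\beta$, are dense. For these, ${\rm Var}\,g$ and $\mathcal D(g)$ converge as $m\to\infty$, and so do the connection probabilities. This is because the gates converge to the Poisson process, and $\ell$ is at most the number of links plus the number of subspins.

The algebraic input is a form of the Lee–Yang theorem [13]. Insert $2\times2$ matrices at points of the wires, and let $Z[\cdots]$ be the sum of $p(\omega)$ times the product of the traces along the loops. This is a tensor network with gate tensors $1-p_x+p_x\Pi$, where $\Pi$ exchanges the two wires. The operators $\Gamma^\pm=\sigma^\pm\otimes1+1\otimes\sigma^\pm$, with $\sigma^\pm$ the off-diagonal matrix units, satisfy

$$
\Gamma^\pm\Pi=\Pi\,\Gamma^\pm=\Gamma^\pm . \tag{6}
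$$

Thus a gate at which $\Gamma^\pm$ is inserted contributes equally in its two states.

Call a polynomial *stable* if it has no zero when all its variables have positive real parts. Products of stable polynomials are stable. Differentiating along a non-negative direction, or setting a variable to zero, gives a stable polynomial or zero [14].

To a matrix $M$ we assign the polynomial $M_{11}z'+M_{12}zz'+M_{21}+M_{22}z$, and we extend this linearly to tensor products. Contracting a wire means applying $\partial_z+\partial_{z'}$ at $z=z'=0$, which preserves stability. The matrices $1+t\sigma^-$, $1+t\sigma^+$, and $1+t\sigma^x$ give $z+z'+t$, $z+z'+tzz'$, and $z+z'+t(1+zz')$. All three are stable in $(z,z',t)$. So is the polynomial of

$$
\Gamma^++u+v\,\Pi+uv\,\Gamma^- , \tag{7}
$$

which is

$$
z_1z_1'(z_2+z_2')+z_2z_2'(z_1+z_1')+u(z_1+z_1')(z_2+z_2')+v(z_1+z_2')(z_2+z_1')+uv(z_1+z_1'+z_2+z_2').
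$$

This is the spanning-tree polynomial of the tetrahedron with opposite edges $u$ and $v$, and it is stable by the matrix-tree theorem. Applying $(1-p)\partial_u+p\,\partial_v$ at $u=v=0$ shows that the gate tensor is stable too. Consequently, any network built from these pieces gives a stable polynomial or zero.

We now derive the variance inequality. Put *marks* on the wires so that the following condition holds in every configuration: each path that leaves a free gate contains, before it first returns to that gate, a mark or another present free gate. The *size* $|L|$ of a set of loops is its number of marks plus its number of passages through present free gates. Let $L_a$ be the loop through a point $a$. We claim that for points $a,b$ on different wires,

$$
{\rm Cov}(f,1_{b\in L_a})^2\le96\,\big\langle|L_a\cup L_b|\big\rangle\;\mathcal E_a(f), \tag{8}
$$

where $\mathcal E_a$ includes only moves of gates on $L_a$. Whether a gate lies on $L_a$ does not depend on its own state. The recursive rebalancing used below is adapted from the transport argument for common bases of matroids in Ref. [15]. Here it is arranged so that the bound survives the limit $\delta\tau\to0$.

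A *demand* $h$ is a real function on finitely many points of the wires. Put $\sigma^-(h)=\sum_vh(v)\sigma_v^-$ and

$$
I(h)=Z[\sigma^+_a\sigma^-(h)]=\tfrac12\sum_\omega p(\omega)2^{\ell(\omega)}h(L_a),
$$

where $h(L)$ is the total demand on $L$. We write $I(h;f)$ for the same sum with an extra factor $f(\omega)$, and call $h$ *balanced* if $I(h)=0$. The initial demand is $1$ at $b$ and $-P(b\in L_a)$ at a point next to $a$. It is balanced, and $I(h;f)=\frac12Z\,{\rm Cov}(f,1_{b\in L_a})$.

A *probe* $\pi$ is either $\sigma^+$ at a mark or $\Gamma^+$ at a gate. To each probe we assign the quadratic form

$$
Q_\pi(h)=-\tfrac12Z[\sigma_a^+\,\pi\,\sigma^-(h)^2].
$$

We write $Q_y$ for the probe at gate $y$. Let $h_y$ be the demand that equals $\frac12$ at the four wire ends adjacent to $y$. By Eq. (6), inserting $\sigma^-(h_y)$ replaces the gate by $\Gamma^-$ in either state. Put $\nu=I(h_y)\ge0$, and let a superscript $s=0,1$ indicate that $\omega_y$ is fixed to $s$.

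Replace gate $y$ by the tensor (7), insert $1+h(v)\sigma^-$ at the demand points and $1+t\sigma^+$ at $a$, and take the coefficient of $t$. The result is $-Q_y(h)+uI^0(h)+vI^1(h)+uv\nu$. It is homogeneous in $(h,u,v)$, and stable or zero. For real $h$ it therefore vanishes identically or has no zero with ${\rm Im}\,u,{\rm Im}\,v>0$. Solving for $v$, we obtain

$$
\nu\,Q_y(h)+I^0(h)I^1(h)\ge0\qquad\text{for every real }h. \tag{9}
$$

We fix the free gates one at a time, keeping the demand balanced. Let $y$ be the next gate, and write $p_1=p_y$, $p_0=1-p_y$. Define

$$
\alpha_s=I^s(h)/\nu,\qquad h^s=h-\alpha_sh_y,\qquad e_y=\nu\sum_sp_s\alpha_s^2=\nu\,\alpha_1^2\,p_1/p_0 ,
$$

where we used $\sum_sp_s\alpha_s=0$. If $\nu=0$, then Eq. (9) and balance give $I^0(h)=I^1(h)=0$, and we put $\alpha_s=0$. The demand $h^s$ is balanced when $\omega_y=s$, and

$$
I(h;f)=\sum_sp_sI^s(h^s;f)+p_1\alpha_1\,I(h_y;D_yf).
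$$

Once all gates are fixed, balance implies $I(h;f)=0$.

Let a bar denote the a priori average over the gates fixed earlier. The last term above is at most $[e_y\,p_0p_1I(h_y;(D_yf)^2)]^{1/2}$ in modulus. Also $h_y(L_a)\le2$, and $p_0p_1[P(\omega)+P(\omega^y)]\le2w$. Iterating and applying the Schwarz inequality once more, we find for the initial demand

$$
I(h;f)^2\le\Big(\sum_y\overline{e_y}\Big)\,2Z\,\mathcal E_a(f). \tag{10}
$$

To bound the first factor, we follow the forms $Q_\pi$ through the same process. The cross terms cancel by Eq. (6), so that

$$
\sum_sp_sQ^s_\pi(h^s)=Q_\pi(h)+\Big(\sum_sp_s\alpha_s^2\Big)Q_\pi(h_y),\qquad Q_\pi(h_y)\le0. \tag{11}
$$

Thus $Q_\pi$ decreases on average. At the end it is non-negative. In fact, a $\sigma^+$ outside $L_a$ contributes a multiple of $h(L_a)=0$. A $\sigma^+$ on $L_a$ cuts that loop into two arcs with opposite total demands, and contributes a positive multiple of a square. It follows that $Q_\pi(h)\ge0$ at every stage.

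Consider the potential

$$
U=\sum_{\rm marks}Q_\pi+\sum_xp_xQ_x .
$$

The second sum runs over the initially free gates, with $p_x$ replaced by $\omega_x$ once $x$ is fixed. By Eq. (6), it is equivalent to placing a probe at every present gate.

When $y$ is fixed, the probes other than $y$ lower $U$ by at least $e_y/2$ on average. To see this, remove gate $y$. There remain two open paths and, say, $\ell'$ closed loops. A configuration with $a$ on one of the paths contributes $2^{\ell'+1}$ to $\nu$, and no other configuration contributes. Since $\frac12\sigma^-(h_y)^2$ acts as $\sigma^-\otimes\sigma^-$, the same configuration contributes $2^{\ell'}$ to $-Q_\pi(h_y)$ for each $\sigma^+$ on the other path. The condition on the marks guarantees at least one.

The probe at $y$ itself changes $U$ by $p_1[Q_y(h^1)-Q_y(h)]$ on average, which vanishes if $\nu=0$. For $\nu>0$, the identity

$$
\Gamma^+(\sigma^-\!\otimes\sigma^-)+(\sigma^-\!\otimes\sigma^-)\Gamma^++\Gamma^-\Gamma^+\Gamma^-=3\Gamma^-
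$$

gives $Q_y(h_y)=-3\nu/4$. The form $R=Q_y+I^0I^1/\nu$ is positive semidefinite by Eq. (9). It satisfies $R(h)\le Q_y(h)$, $R(h^1)=Q_y(h^1)$, and $R(h_y)=\nu/4$. Hence

$$
Q_y(h^1)\le4R(h)+\tfrac43\alpha_1^2R(h_y)\le4Q_y(h)+\tfrac13\alpha_1^2\nu .
$$

Altogether, the average change of $U$ is at most $-e_y/6+3p_yQ_y(h)$.

We sum over $y$, using Eq. (11) and the non-negativity of the final potential. This gives $\sum_y\overline{e_y}\le24\,U_{\rm in}$, where $U_{\rm in}$ is the initial potential. For the initial demand, a $\sigma^+$ contributes only if it lies on $L_a\cup L_b$, and then at most $\frac12p(\omega)2^{\ell}$. Thus $U_{\rm in}\le\frac12Z\langle|L_a\cup L_b|\rangle$, and Eq. (10) proves Eq. (8).

Now order the free gates. Let $\chi_x(\omega)$ be the expected size of the loops through $x$, conditioned on the states $\omega_{\le x}$ of the gates up to $x$. Then, with an absolute constant $K_0$,

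$$
{\rm Var}f\le K_0\sum_{\{\omega,\omega^y\}}w\,(D_yf)^2\Big[1+{\sum_{x<y}}'\,p_x\,\chi_x(\omega)\Big], \tag{12}
$$

where the primed sum runs over the gates on the loops through $y$.

To prove this, expand the variance in martingale increments. Given the gates before $x$, the contribution of $x$ is $q(1-q)(\langle f\rangle^1-\langle f\rangle^0)^2$, where $q\le4p_x$ is the conditional probability that $x$ is present. Turning $x$ on multiplies $2^\ell$ by $\frac12+\frac32\,1_{b\in L_a}$, where $a$ and $b$ lie on its incoming wires. Therefore

$$
(\langle f\rangle^1-\langle f\rangle^0)^2\le2\langle(D_xf)^2\rangle^1+18\,{\rm Cov}^0(f,1_{b\in L_a})^2 .
$$

The first terms sum to at most $4\mathcal E(f)$. To the second we apply Eq. (8), after marking the incoming wires of the present gates that have just been fixed. This yields Eq. (12).

Next, we compare different environments. Fix an integer $r\ge KS^2$, with $K$ sufficiently large depending on $d$. We write $X\lesssim Y$ if $X\le r^\kappa Y$ with $\kappa$ depending only on $d$. The *window* $W_c$ of a cell $c$ consists of the cells within distance $2r$. A gate is *inside* $W_c$ if all cells that it touches belong to $W_c$. Let $\Sigma_c$ be the set of face points of the cells at distances $r$ to $2r$ from $c$. We use three events:

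- $X_a$, for a face point $a$ of $c$: the loop $L_a$ meets $\Sigma_c$.
- $Y_c$: within one slab, $W_c$ contains a self-avoiding path of $r$ bonds, each carrying a link.
- $F_c$: the union of $Y_c$ and these $X_a$.

If $F_{c'}$ fails for all $c'$ within distance $r$ of $c$, then every loop that visits $c$ stays within distance $3r$ of $c$. Indeed, a piece of the loop between successive face points then moves by less than $r$ in space. The loop either stays in its slab, or reaches a face point of such a cell $c'$, after which it cannot jump over $\Sigma_{c'}$. We refer to this fact as *confinement*.

The free links are stochastically dominated by a *test set*, which contains each link gate independently with probability $4p_x$. The union of three test sets occupies a given bond in a given slab with probability at most $24S^2\tau_0$. The degree is at most $3^d$, and $3^d\cdot24S^2\tau_0=24/81<1/{\rm e}$. So this union produces $Y_c$ with probability $\lesssim{\rm e}^{-r}$.

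Let $P$ and $P'$ be two networks that agree inside $W_c$, where some gates may be fixed, and are arbitrary elsewhere. Let $\delta$ be the probability that the fixed links inside $W_c$, together with two independent test sets, produce $Y_c$. We claim that

$$
P(F_c)\lesssim P'(F_c)+\delta . \tag{13}
$$

Since $P(Y_c)\le\delta$, it suffices to treat one event $X_a$. We may assume that $\Sigma_c$ has $M\ge1$ points, and we have $M\lesssim1$. Insert $1+t\sigma^x$ at each of them, and $1+s\sigma^x$ at $a$. The resulting polynomial $Z(t)[1+s\,m(t)]$ is stable, so $m$ is analytic with ${\rm Re}\,m\ge0$ for ${\rm Re}\,t>0$. Harnack's inequality gives

$$
t\,m(1)\le m(t)\le m(1)/t\qquad(0<t\le1).
$$

A loop with $k$ insertions has trace $(1+t)^k+(1-t)^k$, and the sign between the two terms is reversed by $\sigma_a^x$. At $t=1/M$ we have $(1+t)^M\le{\rm e}$, and therefore

$$
P(X_a)/({\rm e}M)\le m(1/M)\le{\rm e}\,P(X_a).
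$$

The same statements hold for the function $m'$ of the second network.

At $t=1$, $m(1)$ is the probability of $X_a$ under the weight $p(\omega)2^{\ell_0}$, where $\ell_0$ counts the loops that avoid $\Sigma_c$. A move changes $\ell_0$ by at most one, so the domination by a test set still holds. Following the idea of disagreement percolation [16], take independent samples of the two networks with this weight. Let $O$ consist of the cells at distance at least $2r$ from $c$, and the cells connected to them by links of either sample. Except with probability $\delta$, $O$ contains no cell within distance $r$ of $c$.

In that case, condition on $O$ and on the gates that touch it. No link leaves $O$, and every face point between $O$ and its complement belongs to $\Sigma_c$. The weight therefore factorizes. The remaining gates have the same conditional distribution in both samples, and they determine $X_a$. Hence $|m(1)-m'(1)|\le\delta$. Combining these inequalities gives $P(X_a)\le{\rm e}M^2[{\rm e}MP'(X_a)+\delta]$, which proves Eq. (13).

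We now return to the simulated system and use Eq. (2). If there are at least two slabs, each has thickness at least $\tau_0/2$. Thus, for small $\delta\tau$,

$$
P(F_c)\lesssim A\,{\rm e}^{-r\tau_0/2\xi}.
$$

We choose

$$
r=\lceil KS^2\xi\ln(4AS\xi N)\rceil,\qquad \varepsilon=N^4A\,{\rm e}^{-r\tau_0/2\xi}. \tag{14}
$$

For any fixed $\kappa$, a sufficiently large $K$ makes $r^\kappa\varepsilon\le\frac12$.

Fix an ordering of all gates. Let $\theta_c(\omega)$ be the largest conditional probability of $F_c$ that can be obtained in the following way. Choose any initial segment of the ordering, fix its gates inside $W_c$ to their states in $\omega$, and fix all gates not inside $W_c$ arbitrarily. Then $\theta_c$ depends only on the gates inside $W_c$. Let $m_c$ be the number of present gates touching $c$. We call $c$ *atypical* if $\theta_c>1/(2N^3)$, *dense* if $m_c>r$, and *bad* if it is either. We put

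$$
n(\omega)=\#\{\text{atypical cells}\}+\sum_c\max(m_c-r,0).
$$

If $c$ is not atypical, then $F_c$ does not occur in $\omega$, since the segment may contain all gates.

The sum of $p_x$ over the gates touching a cell is at most $\lambda=S^2+1$. A move changes $n$ by $\lesssim1$, and it can lower $n$ only within distance $2r$ of a bad cell. Consequently,

$$
\sum_{x:\,n(\omega^x)<n(\omega)}w\ \lesssim\ n(\omega)P(\omega). \tag{15}
$$

For any states $\eta$ of the gates not inside $W_c$, we have

$$
P(c\text{ is atypical}\,|\,\eta)\lesssim\varepsilon/N. \tag{16}
$$

In fact, Eq. (13) gives $\theta_c\lesssim\max_xP(F_c|\eta,\omega_{\le x})+\delta(\omega)$, where $\delta(\omega)$ is computed from all links of $\omega$ inside $W_c$. The conditional mean of $\delta(\omega)$ is $\lesssim{\rm e}^{-r}$. The first term is the maximum of a non-negative martingale. Its mean is $P(F_c|\eta)\lesssim P(F_c)+{\rm e}^{-r}$, again by Eq. (13). The inequalities of Doob and Markov now give Eq. (16).

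From these estimates we deduce that every function $f(\omega)$ satisfies

$$
\langle nf^2\rangle\lesssim\mathcal E(f)+\varepsilon\langle f^2\rangle. \tag{17}
$$

First we treat the dense cells. Put $b_k=k\langle f^2;m_c=k\rangle$, and let $\mathcal E_k$ be the part of $\mathcal E(f)$ due to moves between $m_c=k$ and $m_c=k-1$. For a present gate $x$,

$$
P(\omega)f(\omega)^2\le4w(D_xf)^2+8p_xP(\omega^x)f(\omega^x)^2 .
$$

Summing over the gates touching $c$ gives $b_k\le4\mathcal E_k+\frac12b_{k-1}$ for $k-1\ge16\lambda$. Iterating from $k=\lfloor r/2\rfloor$, we obtain

$$
\langle m_cf^2;m_c>r\rangle\le8\sum_k\mathcal E_k+r\,2^{-r/2}\langle f^2\rangle. \tag{18}
$$

For the atypical cells, let $\varphi=f$ when no cell of $W_c$ is dense, and $\varphi=0$ otherwise. Condition on $\eta$. Mark the face points that bound the cells of $W_c$, and the incoming wires of the fixed present gates touching $W_c$. The condition on the marks holds, because a path leaving a gate must meet a present gate or a face point before it leaves its cell.

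A move that changes $\varphi$ has an endpoint with no dense cell in $W_c$. For such a move, the bracket in Eq. (12) is $\lesssim1$. Hence $\langle{\rm Var}(\varphi|\eta)\rangle\lesssim\mathcal E_W(\varphi)$, where $\mathcal E_W$ includes only moves inside $W_c$. From a configuration with a dense cell in $W_c$, at most $r+1$ moves lead to one without, and so

$$
\mathcal E_W(\varphi)\lesssim\mathcal E_W(f)+\langle f^2;\ W_c\text{ has a dense cell}\rangle .
$$

Moreover,

$$
\langle\varphi^2;c\text{ atypical}\,|\,\eta\rangle\le2{\rm Var}(\varphi|\eta)+2P(c\text{ atypical}|\eta)\,\langle\varphi^2|\eta\rangle .
$$

We use Eqs. (16) and (18) and sum over $c$. Since each gate lies inside $\lesssim1$ windows, Eq. (17) follows.

We can now compare with the algorithm. Let $f(\omega)=\langle g|\omega\rangle+{\rm const}$. At one endpoint $\omega$ of any move, the gate joins two distinct loops $L$ and $L'$. The other endpoint admits exactly those sign assignments in which these two loops agree. Therefore

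$$
f(\omega^x)-f(\omega)=\langle g\,s_Ls_{L'}|\omega\rangle ,
$$

where $s_L$ is the sign of $L$. By Bessel's inequality, the squares of these coefficients, summed over pairs of loops, are at most ${\rm Var}(g|\omega)$.

Each coefficient occurs with total weight at most $P(\omega)\sum_{x\in L}(\omega_x+4p_x)$. This sum over $x$ is $\lesssim1+n$. If $L$ visits a cell farther than $3r$ from all bad cells, this follows from confinement. Otherwise, every cell visited by $L$ is within distance $3r$ of a bad cell. Thus

$$
\sum_{\rm moves}\frac{w\,(D_xf)^2}{1+n}\lesssim\mathcal D(g), \tag{19}
$$

where $n$ may be evaluated at either endpoint.

Let $B\lesssim1$ bound the change of $n$ in a move, as well as the implicit factors in Eqs. (15) and (17). Put $n_0=3B^2$ and $\psi=\min(1,\sqrt{n_0/n})$, and apply Eq. (17) to $f\psi$. Its left-hand side becomes $\langle f^2\min(n,n_0)\rangle$. For a move with $n(\omega)\ge n(\omega')$, we write the difference of $f\psi$ as

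$$
\psi(\omega')[f(\omega)-f(\omega')]+f(\omega)[\psi(\omega)-\psi(\omega')].
$$

Since $\psi^2\lesssim1/(1+n)$, the first term contributes $\lesssim\mathcal D(g)$ by Eq. (19). In the second, the difference of $\psi$ vanishes unless $n(\omega)>n_0$, and its square is then at most $2B^2n_0/n(\omega)^3$. By Eq. (15), it contributes at most $(4B^4/n_0)\langle f^2;n>n_0\rangle$ to the right-hand side. This is less than half of the left-hand side. We conclude that

$$
\langle f^2;n\ge1\rangle\lesssim\mathcal D(g)+\varepsilon\langle f^2\rangle. \tag{20}
$$

Finally, let $\varphi=f\,1_{n=0}$, and choose the constant in $f$ so that $\langle\varphi\rangle=0$. This is possible because Eq. (17), applied to a constant, gives $\langle n\rangle<1$. We apply Eq. (12) to the whole network, with all face points marked.

Every move that changes $\varphi$ has an endpoint $\omega$ with $n=0$. There all loops are confined, so the primed sum of $p_x$ is $\lesssim1$. Given $\omega_{\le x}$, each $F_c$ has probability at most $\theta_c\le1/(2N^3)$. When no $F_c$ occurs, the loops through $x$ are confined, and their contribution to $\chi_x$ is $\lesssim1$. The remaining event has probability at most $N^{-2}$, and the total size of all loops has conditional second moment $\lesssim N^2$. Hence $\chi_x\lesssim1$, and $\langle\varphi^2\rangle\lesssim\mathcal E(\varphi)$.

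These moves have $n\lesssim1$ at both endpoints. If a move goes from $\omega$ with $n=0$ to $\omega'$ with $n\ge1$, we use $f(\omega)^2\le2(D_xf)^2+2f(\omega')^2$. Equations (15) and (19) then give $\mathcal E(\varphi)\lesssim\mathcal D(g)+\langle f^2;n\ge1\rangle$. With Eq. (20), we arrive at

$$
\langle f^2\rangle=\langle\varphi^2\rangle+\langle f^2;n\ge1\rangle\lesssim\mathcal D(g)+\varepsilon\langle f^2\rangle .
$$

The last term is absorbed by the choice (14). Since ${\rm Var}\,g={\rm Var}f+\mathcal D(g)$, we have $\tau_{\rm rel}\lesssim1$. Inserting the value of $r$ and $N\le N_{\rm s}(1+\beta/\tau_0)$ completes the proof of Eq. (4).

As an application, we consider the uniform spin-$S$ ring of even length $L\ge4$, with $J=1$. Its ground state is a unique singlet [17]. Suppose that its gap is at least $\Delta>0$ for all even $L$. We show that Eq. (2) then holds for all $L$ and $\beta$, with $A$ and $\xi$ depending only on $S$ and $\Delta$.

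We use the clustering theorem of Nachtergaele and Sims (Theorem 2 of Ref. [18]). For a unique ground state with gap $\Delta_L$, it bounds the correlation of two single-site observables with zero mean by ${\rm const}\times{\rm e}^{-\mu|i-j|}$, for imaginary times $0\le\tau\le2\mu|i-j|/\Delta_L$. The constant and a positive lower bound on $\mu$ depend only on $S$ and $\Delta$. Together with the elementary bound $S^2{\rm e}^{-\Delta_L\tau}$, this gives Eq. (2) at zero temperature, uniformly in $L$.

To pass to finite temperature, we choose a new value of $r$, independent of $L$ and $\beta$. Suppose first that both $L$ and the number of slabs exceed $20r$. In Eq. (13), take for $P'$ the same ring with many more slabs of the same thickness, arranged to agree with the given system inside $W_c$. If its temperature is low enough and $\delta\tau$ is small, then $P'(F_c)\lesssim{\rm e}^{-\gamma r}$, with $0<\gamma\le1$ depending only on $S$ and $\Delta$. Hence, in the given system, $P(F_c|\eta)\lesssim{\rm e}^{-\gamma r}$ for every $\eta$.

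Call $c$ *open* if some loop visiting $c$ reaches distance $3r+1$. This event is determined inside the ball of that radius. By confinement, its conditional probability given the outside of the ball is at most some $q\lesssim{\rm e}^{-\gamma r}$. Put $s=6r+3$, and fix $r$ so large that $(2s+1)^2q\le\frac12$.

Follow a loop from a cell $c_0$ to a cell at distance $D$. Let $c_{j+1}$ be the cell that follows its last visit within distance $s-1$ of $c_j$. This produces $k=\lfloor D/s\rfloor$ open cells with disjoint balls, and there are at most $(2s+1)^{2k}$ possible sequences. The probability of such a loop is thus at most $2^{-k}$, which gives Eq. (2).

Two cases remain.

- If there are at most $20r$ slabs, then $\beta$ is bounded. Each bond carries no link with a conditional probability bounded away from zero, so connections decay exponentially along the ring.
- If $L\le20r$, there are only finitely many Hamiltonians. Each term of the spectral representation of $G$ contains an excited state, and is bounded by $S^2{\rm e}^{-\Delta|\tau-\tau'|}$.

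Thus Eq. (4) applies to every uniformly gapped ring.

For $S=1$, a computer-assisted proof [19] shows that $\Delta_L>\frac{4}{105}\ln\frac{80}{79}$ for all even $L\ge60$. This has since been improved to $\Delta_L>0.0729$ for even $L\ge36$ [20]. The finitely many shorter rings are gapped as well. We conclude that there are absolute constants $K$ and $\kappa$ such that

$$
\tau_{\rm rel}\le K\,\big\{\ln[L(1+\beta)]\big\}^{\kappa}\qquad\text{for }S=1,\ \text{all even }L\ge4,\ \text{and all }\beta>0. \tag{21}
$$

For $S=2$ and 3, the same conclusion is conditional on the Haldane gap, for which Ref. [4] gives numerical evidence.

Equation (21) excludes any power-law slowing down with the length or the inverse temperature, in particular along the sequence $L=2S/T$ used in Ref. [4]. It applies to the unmodified multi-cluster algorithm and to all observables, whereas the earlier evidence concerned one measured quantity. More generally, Eq. (4) shows that any slowing down near a transition is at most polynomial in $\xi$ and $S$, up to logarithms. On the other hand, the exponents have not been optimized, and we have not proved the strictly size-independent bound suggested by the simulations. Also, $\tau_{\rm rel}$ controls correlations in equilibrium. A correspondingly short bound on the thermalization time from an arbitrary initial configuration remains open.

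---

[1] H. G. Evertz, G. Lana, and M. Marcu, Phys. Rev. Lett. **70**, 875 (1993).

[2] B. B. Beard and U.-J. Wiese, Phys. Rev. Lett. **77**, 5130 (1996).

[3] N. Kawashima and J. E. Gubernatis, Phys. Rev. Lett. **73**, 1295 (1994); K. Harada, M. Troyer, and N. Kawashima, J. Phys. Soc. Jpn. **67**, 1130 (1998).

[4] S. Todo and K. Kato, Phys. Rev. Lett. **87**, 047203 (2001); cond-mat/9911047.

[5] E. Crosson and A. W. Harrow, arXiv:1812.02144.

[6] R. L. Mann, arXiv:2608.19489.

[7] J. Takahashi, S. Slezak, and E. Crosson, arXiv:2411.01452.

[8] C. Rayudu and J. Takahashi, arXiv:2509.21683.

[9] S. Wayland, Z. Jorquera, and A. Kolla, arXiv:2610.03670; S. Bravyi, D. Gosset, Y. Liu, and B. Wong, arXiv:2607.14401.

[10] A. Blanca, P. Caputo, A. Sinclair, and E. Vigoda, Random Struct. Algorithms **55**, 584 (2019).

[11] M. Aizenman and B. Nachtergaele, Commun. Math. Phys. **164**, 17 (1994).

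[12] For shuffles by independent transpositions, see O. Angel and A. E. Holroyd, "Perfect shuffling by lazy swaps," Electron. Commun. Probab. **23** (2018).

[13] T. Asano, J. Phys. Soc. Jpn. **29**, 350 (1970); M. Suzuki and M. E. Fisher, J. Math. Phys. **12**, 235 (1971). For the tensor formulation, see B. Wong, S. Bravyi, D. Gosset, and Y. Liu, arXiv:2602.03605. For decay of correlations in a non-zero field, see C. Rayudu and J. Takahashi, arXiv:2607.10765.

[14] Y.-B. Choe, J. G. Oxley, A. D. Sokal, and D. G. Wagner, Adv. Appl. Math. **32**, 88 (2004).

[15] OpenAI, "Approximate counting of common bases of two matroids," preprint (2026), github.com/openai/math. See also X. Chen and K. Liu, arXiv:2610.06724.

[16] J. van den Berg and C. Maes, Ann. Probab. **22**, 749 (1994).

[17] E. Lieb and D. Mattis, J. Math. Phys. **3**, 749 (1962).

[18] B. Nachtergaele and R. Sims, Commun. Math. Phys. **265**, 119 (2006); math-ph/0506030.

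[19] OpenAI, "The periodic spin-one Haldane gap," preprint (2026), github.com/openai/math.

[20] S. Lu, arXiv:2611.11049.
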